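\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\one}{\mathbf 1}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\ee}{\mathfrak e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\title[The Euler limit from entropy bounds]{The compressible Euler limit of the Boltzmann equation in slab symmetry from entropy bounds}
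\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hard-sphere Boltzmann equation with one periodic space variable and three velocity variables, as the Knudsen number $\eps$ tends to zero. We prove that solutions converge to the solution of the full compressible Euler system for as long as the latter has no shock, provided only that the \emph{relative entropy} of the initial data tends to zero. The Euler flow may contain contact discontinuities and rarefaction waves of any strength. For Lipschitz flows the relative entropy is bounded by a multiple of its initial value plus $O(\eps)$. Bounded data far from local equilibrium are also covered. No uniform control of large velocities is assumed. The main step is a scale-invariant bound of the entropy flux by the entropy production, obtained by touching the density with a polynomial barrier, one collision at a time.
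\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann equation}

A gas of hard spheres whose state depends on one space coordinate is described by a density $f(t,x,v)\ge0$, with $x\in\T=\R/\mathbb Z$ and $v\in\R^3$. It solves
\begin{equation}\label{eq:B}
\partial_tf+v_1\partial_xf=\frac1\eps\,Q(f,f),
\end{equation}
where $\eps\in(0,\frac12]$ is the \emph{Knudsen number} and
\[
Q(f,f)=\int_{\R^3}\int_{\Sp}(f'f'_*-ff_*)\,|v-v_*|\dd\sigma\dd v_*=Q^+(f,f)-\nu_ff,\qquad \nu_f(v)=\int_{\R^3}|v-v_*|f_*\dd v_* .
\]
Here $\mathrm d\sigma$ is the uniform probability measure, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
The density, velocity, temperature and specific entropy of the gas are defined by
\[
\rho=\int f\dd v,\quad \rho u=\int vf\dd v,\quad 3\rho\theta=\int|v-u|^2f\dd v,\quad \rho s=-\int f\log f\dd v .
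\]
With $\mathrm d\mu=|v-v_*|\dd\sigma\dd v_*\dd v$, the \emph{collision rate} and the \emph{entropy production} are
\[
N=\int ff_*\dd\mu,\qquad D=\frac14\int(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}\dd\mu .
\]
The entropy production vanishes on the Maxwellians $\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}$. One therefore expects $f$ to approach, as $\eps\to0$, a local Maxwellian $\tilde M(t,x,v)$ whose parameters $(\tilde\rho,\tilde ue_1,\tilde\theta)$ solve the \emph{compressible Euler system}
\begin{equation}\label{eq:E}
\begin{cases}
\partial_t\tilde\rho+\partial_x(\tilde\rho\tilde u)=0,\\
\partial_t(\tilde\rho\tilde u)+\partial_x(\tilde\rho\tilde u^2+\tilde p)=0,\qquad\qquad \tilde p=\tilde\rho\tilde\theta,\\
\partial_t(\tilde\rho\tilde u^2+3\tilde p)+\partial_x(\tilde\rho\tilde u^3+5\tilde p\tilde u)=0 .
\end{cases}
\end{equation}

\subsection{The question at hand}

The physical measure of the distance from $f$ to a Maxwellian $M$ is the \emph{relative entropy}
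\[
h(f|M)=\int_{\R^3}\Big(f\log\frac fM-f+M\Big)\dd v,\qquad H(f|M)=\int_\T h(f|M)\dd x .
\]

\medskip\noindent
\textbf{Problem (Euler limit in relative entropy).} Let $\tilde M$ correspond to a regular solution of the Euler system, and let $f_\eps$ be solutions of the Boltzmann equation with $H(f_\eps(0)|\tilde M(0))\to0$. Does $H(f_\eps(t)|\tilde M(t))\to0$ at later times?
\medskip

This is the form in which the compressible Euler limit is posed as an open problem in \cite[Chapter~6]{SR}. There are two obstructions. The first is that renormalised solutions \cite{DL} are not known to satisfy the local conservation laws. The second concerns \emph{large velocities}: the time derivative of the relative entropy contains the energy flux, which is cubic in $v$, whereas entropy bounds control only quadratic moments.

In slab symmetry the first obstruction was recently removed by Zhu \cite{Zhu}, who constructed global bounded solutions for large data. His bounds degenerate as $\eps\to0$, so the second obstruction remains. We overcome it here.

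\subsection{Known results on the Euler limit}

\subsubsection{Perturbative constructions}
Nishida \cite{Ni} and Ukai and Asano \cite{UA} treated analytic data near a global Maxwellian. Caflisch \cite{Ca} showed that a smooth Euler flow is the limit of a particular family of solutions, built from a truncated Hilbert expansion. See also \cite{GJJ}, and \cite{La} for initial layers. In one space dimension similar families have been built around rarefaction waves \cite{XZ}, contact discontinuities \cite{HWY}, shocks \cite{Yu} and their superpositions \cite{HWWY,CKK}, under restrictions on the strength of the waves or on the range of temperatures. In all these works the solution is a small perturbation of an explicit approximation, in norms much stronger than the entropy.

\subsubsection{Entropy methods}
Bardos and Golse \cite{BG} derived the Euler system and its entropy inequality under convergence assumptions. The relative entropy method in statistical physics is due to Yau \cite{Yau}. Olla, Varadhan and Yau \cite{OVY} applied it to the Euler limit of a noisy particle system, and had to modify the kinetic energy at large momenta because of the cubic term. Berthelin and Vasseur \cite{BV} applied it to a relaxation model of isentropic gas dynamics. For the Boltzmann equation, entropy methods have succeeded in incompressible regimes \cite{GSR,SR}. To our knowledge the problem above had not been solved for \eqref{eq:B}.

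\subsection{Main results}

\begin{defn}[Solutions of the Boltzmann equation]\label{d:sol}
A \emph{solution} of \eqref{eq:B} is a mild solution which is positive almost everywhere, has total mass one, and is such that for some $q>6$ the function $\jv^qf$ is bounded on every bounded time interval.
\end{defn}

By \cite[Theorem~1.1 and Corollary~1.2]{Zhu}, every nonnegative datum with $\jv^qf_0\in L^\infty$, $q>6$, launches a unique global solution with this decay. For fixed $\eps$, the bound on $\jv^qf$ over $[0,T]$ depends only on $T$, $q$ and $\|\jv^qf_0\|_\infty$. Positivity propagates along characteristics. The positivity and decay in Definition~\ref{d:sol} are qualitative, and no estimate in the limit $\eps\to0$ is assumed for them.

\begin{defn}[Shock-free flows]\label{d:flow}
A \emph{shock-free flow} on $[0,T]$ is a weak solution of \eqref{eq:E} of total mass one such that:
\begin{itemize}
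\item $(\tilde\rho,\tilde u,\tilde\theta)\in C([0,T];L^1(\T))\cap L^\infty(0,T;BV(\T))$, and $\tilde\rho,\tilde\theta$ are bounded away from zero;
\item $\tilde u$ and $\tilde p$ are Lipschitz on $[t_0,T]\times\T$ for every $t_0>0$;
\item $\partial_x\tilde u$ is bounded from below on $(0,T]\times\T$.
\end{itemize}
\end{defn}

\begin{thm}[Euler limit]\label{t:main}
Let $\tilde M$ be the local Maxwellian of a shock-free flow on $[0,T]$, and let $f_\eps$ be solutions of \eqref{eq:B}.
\begin{enumerate}
\item\label{i:1} \textbf{Lipschitz flows.} Assume that $(\tilde\rho,\tilde u,\tilde\theta)$ is Lipschitz on $[0,T]\times\T$ and that $H(f_\eps(0)|\tilde M(0))\le1$. Then, with $C$ depending only on the flow,
\[
\sup_{0\le t\le T}H(f_\eps(t)|\tilde M(t))\le C\big(H(f_\eps(0)|\tilde M(0))+\eps\big).
\]
\item\label{i:2} \textbf{Contact discontinuities and rarefaction waves.} For any shock-free flow, if $H(f_\eps(0)|\tilde M(0))\to0$ as $\eps\to0$, then $H(f_\eps(t)|\tilde M(t))\to0$ uniformly on compact subsets of $[0,T)$.
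\item\label{i:3} \textbf{Data out of equilibrium.} Assume that $f_\eps(0)=f_0$ does not depend on $\eps$, and has the same density, velocity and temperature as $\tilde M(0)$. Then $H(f_\eps(t)|\tilde M(t))\to0$ uniformly on compact subsets of $(0,T)$.
\end{enumerate}
\end{thm}

\begin{remarks}
\begin{enumerate}
\item Convergence in relative entropy implies $\jv^2(f_\eps-\tilde M)\to0$ in $L^1$. In particular the mass, momentum and energy densities converge strongly.
\item No regularity of $f_\eps(0)$ and no rate of convergence are required. The data may oscillate with large amplitude on small sets, and their moments of order larger than two may be unbounded in $\eps$.
\item Any state with $\tilde u=0$, constant pressure and a $BV$ temperature bounded away from zero is a shock-free flow for all times. So is, for a short time, a Riemann fan without vacuum made of two rarefaction waves and a contact discontinuity, glued to a smooth flow. There is no restriction on the size of the jumps.
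\end{enumerate}
\end{remarks}

The proof rests on an inequality for functions of $v$ alone. Put
\[
\tau=\frac1\rho,\qquad P=\rho\theta_1=\int(v_1-u_1)^2f\dd v,\qquad \Psi=\rho\int(v_1-u_1)f\log f\dd v .
\]
Up to its sign and the factor $\rho$, the quantity $\Psi$ is the entropy flux through a surface that moves with the gas.

\begin{thm}[Entropy flux and entropy production]\label{t:flux}
There is an absolute constant $C$ such that every nonzero $f=f(v)\ge0$ with finite mass, energy and entropy production satisfies
\[
|\Psi|\le C\big(\sqrt{ND}+D\big),\qquad
\cR:=s-\log\tau-\frac32\log(2\pi e\theta_1)\le C\Big(\sqrt{\frac DN}+\frac DN\Big).
\]
\end{thm}

One consequence holds for all times, even after shocks have formed. Let $m(t,x)$ be the \emph{mass coordinate}, defined by $\partial_xm=\rho$, $\partial_tm=-\rho u_1$ and $m(0,0)=0$. Let $M_0$ be the standard Maxwellian.

\begin{thm}[Second law along particle paths]\label{t:second}
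Let $f$ be a solution of \eqref{eq:B} with $H(f(0)|M_0)\le H_0$. For every $1$-periodic Lipschitz function $\phi\ge0$ and all $0\le t_1\le t_2\le T$,
\[
\int_\T\phi(m)\,\rho s\dd x\,\Big|_{t=t_2}\ge\int_\T\phi(m)\,\rho s\dd x\,\Big|_{t=t_1}-\frac{C(H_0,T)\,\|\phi'\|_\infty}{|\log\eps|}.
\]
\end{thm}

Thus, in the limit, no material layer loses entropy. In particular weak limits of the specific entropy in the mass coordinate obey the minimum principle of gas dynamics \cite{Ta}.

\subsection{Large velocities and polynomial barriers}

Pointwise bounds for the Boltzmann equation go back to Carleman \cite{Car}, and a comparison principle was developed by Gamba, Panferov and Villani \cite{GPV}. The idea we use is that of Imbert, Mouhot and Silvestre \cite{IMS}, who work without angular cutoff. They compare $f$ with a barrier that decays like a power of $|v|$, and write the collision operator at a contact point in Carleman's variables. They then separate the collisions that involve the bulk of the mass from those that involve only fast particles. The former have a favourable geometry, and the latter are rare. An integrated version of this argument appears in \cite{OS}.

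These works assume pointwise bounds on the hydrodynamic fields, and the barrier is never crossed. Neither is true in our setting. We therefore apply the argument to each collision separately: the smallest multiple of the barrier that lies above $f$ at the four velocities involved touches $f$ at one of them. The conclusion is that whatever lies above the barrier is paid for by entropy production (Proposition~\ref{p:above}). Scaling takes the place of the hydrodynamic bounds.

\subsection{Strategy of proof}

We never estimate the energy flux. We multiply the relative entropy density by the reference temperature, which gives the \emph{relative energy} used for weak-strong uniqueness in fluid mechanics \cite{Da,FN,BF}. The energy then enters only through its total conservation, and the term to be controlled is the entropy flux $\int v_1f\log f$. This is not bounded by energy and entropy either, since $f$ may be very large. But if the reference flow is written in the mass coordinate, only the part $\Psi$ of that flux remains. Theorem~\ref{t:flux} bounds $\Psi$ in terms of $N$ and $D$.

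The collision rate $N$ is controlled by an interaction functional of the type introduced by Bony \cite{Bo} and Cercignani \cite{Ce}, in the form given by Zhu \cite{Zhu}. We localise it to short intervals, so that it gains a small factor. The price of the mass coordinate is that the pressure is no longer dominated by the energy. A virial identity repairs this. Rarefaction waves are handled by a sign argument, as Chen, Frid and Li \cite{CFL} did for the Euler system itself.

\subsection{Open questions}

\begin{itemize}
\item Theorem~\ref{t:main} stops at the first shock. Theorem~\ref{t:second} does not, but it is not enough to identify the limit.
\item Theorem~\ref{t:flux} does not involve the space variable. The mass coordinate and the interaction functional, however, are one-dimensional, and the problem remains open in higher dimension.
\item We use that the collision kernel is homogeneous of degree one in $v-v_*$, like the transport velocity. Softer kernels are not covered.
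\end{itemize}

\subsection{Organisation of the article}
Section~\ref{s:prelim} collects preliminary facts. Section~\ref{s:coll} contains the barrier argument and the proof of Theorem~\ref{t:flux}. Theorem~\ref{t:second} and the first two parts of Theorem~\ref{t:main} are proved in Section~\ref{s:proof}, and the third part in Section~\ref{s:layer}.

\subsection{Notation}
We write $\jv=(1+|v|^2)^{1/2}$ and $\Phi(z)=z-1-\log z$. For functions of $v$ we set $\|\xi\|^2=\int\xi^2$ and $\|\xi\|_*^2=\int\jv\xi^2$. The distance between the parameters of two Maxwellians is denoted by $d(M_1,M_2)$. The symbol $\lesssim$ hides a constant which never depends on $f$ or $\eps$. In Sections~\ref{s:prelim} and~\ref{s:coll} this constant is absolute, or depends only on a compact set of Maxwellians when one is given.

\section{Preliminary results}\label{s:prelim}

\subsection{Carleman representation}

The measure $\mu$ is invariant under the exchange of $v$ with $v_*$, and under the exchange of $(v,v_*)$ with $(v',v'_*)$. Carleman's change of variables \cite{Car,Vi} reads
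\begin{equation}\label{eq:carl}
\iint F(v',v'_*)\,|v-v_*|\dd\sigma\dd v_*=\frac1\pi\int_{z\in\R^3}\int_{w\in v+(z-v)^\perp}F(w,z)\,\frac{\mathrm dw\dd z}{|z-v|},
\end{equation}
where $v_*=w+z-v$. The choice $F(w,z)=\phi_1(w)\phi_2(z)$ defines $Q^+(\phi_1,\phi_2)(v)$, which is symmetric in $\phi_1,\phi_2$. The next lemma is a simple form of the regularising property of $Q^+$ discovered by Lions \cite{Li}.

\begin{lemma}[Gain term]\label{l:gain}
\begin{enumerate}
\item If $0\le\phi\le\lambda$, then $Q^+(\phi,\phi)(v)\lesssim\lambda^{5/6}\|\phi\|_{L^1}^{2/3}\nu_\phi(v)^{1/2}$.
\item If $\phi_n\to\phi$ weakly-$*$ in $L^\infty$, with supports in a fixed ball, then $Q^+(\phi_n,\phi_n)\to Q^+(\phi,\phi)$ in $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $v$ and put $\Gamma(e)=\int_0^\infty t\,\phi(v+te)\dd t$ for $e\in\Sp$. Let $\mathcal F\Gamma(e)$ be the integral of $\Gamma$ over the great circle orthogonal to $e$. In polar coordinates, and with the surface measure on $\Sp$, formula \eqref{eq:carl} gives $Q^+(\phi,\phi)(v)=\pi^{-1}\int\Gamma\,\mathcal F\Gamma$. Since $\int_{\Sp}\delta(\omega\cdot e)\delta(\omega\cdot e')\dd\omega=2/|e\times e'|$, we have
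\begin{equation}\label{eq:funk}
\|\mathcal F\Gamma\|_{L^2}^2=\iint\frac{2\,\Gamma(e)\Gamma(e')}{|e\times e'|}\dd e\dd e'\lesssim\|\Gamma\|_{L^{3/2}}^2 .
\end{equation}
The last step is Young's inequality, the kernel being bounded in $L^{3/2}$ in each variable.

For $n=2,3$ and $r>0$ we have $\Gamma(e)\le\lambda r^2/2+r^{1-n}\int_0^\infty t^n\phi(v+te)\dd t$. Optimising in $r$ and integrating in $e$ gives $\|\Gamma\|_{L^{3/2}}\lesssim\lambda^{1/3}\|\phi\|_{L^1}^{2/3}$ and $\|\Gamma\|_{L^2}^2\lesssim\lambda\nu_\phi(v)$. This proves (1).

In (2), $\Gamma_n\to\Gamma$ weakly-$*$ in $L^\infty(\Sp)$. The kernel in \eqref{eq:funk} is integrable, so $\mathcal F\Gamma_n\to\mathcal F\Gamma$ strongly in $L^2$. Hence $Q^+(\phi_n,\phi_n)$ converges at every $v$. These functions are uniformly bounded and supported in a fixed ball, so they converge in $L^1$.
\end{proof}

\subsection{Lower bounds on the entropy production}

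The inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:hell}
\int\big(\sqrt{ff_*}-\sqrt{f'f'_*}\big)^2\dd\mu\le D,\qquad \int|Q(f,f)|\dd v\le\int|ff_*-f'f'_*|\dd\mu\le2\sqrt{ND}.
\end{equation}
Given a Maxwellian $M$ and $\xi\in L^2$, let $\xi^\perp$ be the component of $\xi$ orthogonal to $\sqrt M\operatorname{span}\{1,v,|v|^2\}$. The classical coercivity of the linearised hard-sphere operator \cite{CIP,SR} states that, with $\varphi=\xi/\sqrt M$,
\begin{equation}\label{eq:gap}
\|\xi^\perp\|_*^2\lesssim\int MM_*(\varphi+\varphi_*-\varphi'-\varphi'_*)^2\dd\mu,
\end{equation}
uniformly for $M$ in a compact set. We use it through square roots, as in \cite{GSR}.

\begin{lemma}[Coercivity near a Maxwellian]\label{l:coer}
Let $M$ lie in a compact set and let $\xi=\sqrt f-\sqrt M$, with $\|\xi\|_*<\infty$. If $\|\xi\|$ is small enough, then $\|\xi^\perp\|_*\lesssim\sqrt D+\|\xi\|\,\|\xi-\xi^\perp\|$.
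\end{lemma}

\begin{proof}
We have
\[
\sqrt{ff_*}-\sqrt{f'f'_*}=\sqrt{MM_*}\,(\varphi+\varphi_*-\varphi'-\varphi'_*)+\xi\xi_*-\xi'\xi'_*,
\]
and $\int\xi^2\xi_*^2\dd\mu\le2\|\xi\|^2\|\xi\|_*^2$. So \eqref{eq:hell} and \eqref{eq:gap} give $\|\xi^\perp\|_*\lesssim\sqrt D+\|\xi\|\,\|\xi\|_*$. Now write $\|\xi\|_*\le\|\xi^\perp\|_*+C\|\xi-\xi^\perp\|$ and absorb the first term.
\end{proof}

\subsection{Relative entropy}

Let $\bar M$ have density $1/\bar\tau$, velocity $Ue_1$ and temperature $\bar\theta$. A direct computation gives
\begin{equation}\label{eq:e}
\frac{h(f|\bar M)}\rho=\frac{|u-Ue_1|^2}{2\bar\theta}+\Phi\Big(\frac\tau{\bar\tau}\Big)+\frac32\Phi\Big(\frac\theta{\bar\theta}\Big)+k,\qquad k:=\log\tau+\frac32\log(2\pi e\theta)-s\ge0 .
\end{equation}
For $y$ in a compact subset of $(0,\infty)$ we have $\Phi(yz)\lesssim\Phi(z)+|y-1|^2$. Moreover $\rho\lesssim1+h(f|\bar M)$. Hence, for $M_1,M_2$ in a compact set,
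\begin{equation}\label{eq:tri}
h(f|M_1)\lesssim h(f|M_2)+\min(1,\rho)\,d(M_1,M_2)^2 .
\end{equation}
We shall also use Gibbs' inequality, $-\int f\log f\le-\int f\log F$ whenever $F>0$ has the same mass as $f$.

\subsection{Balance laws and the mass coordinate}

Let $f$ be a solution. Since $q>6$, the function $\jv^2Q(f,f)$ is integrable, and mass, momentum and energy are conserved locally. The local entropy inequality holds as well. To see it, multiply \eqref{eq:B} by $1+\log(f+\delta M_0)$, replace $Q(f,f)$ by $Q(f+\delta M_0,f+\delta M_0)$ at the cost of an error $O(\delta|\log\delta|)$, and use Fatou's lemma as $\delta\to0$.

For a Lipschitz function $\varphi(t,x)$, write $\dot\varphi=\partial_t\varphi+u_1\partial_x\varphi$. The total energy is constant, and
\begin{align}
\ddt\int\rho\varphi\dd x&=\int\rho\dot\varphi\dd x,\qquad
\ddt\int\rho u_1\varphi\dd x=\int\big(\rho u_1\dot\varphi+P\partial_x\varphi\big)\dd x,\label{eq:bal}\\
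\ddt\int\rho s\varphi\dd x&\ge\int\Big(\rho s\dot\varphi-\tau\Psi\,\partial_x\varphi+\frac1\eps\varphi D\Big)\dd x\qquad\text{if }\varphi\ge0 .\label{eq:ent}
\end{align}
These relations are understood after integration between any two times.

The mass coordinate $m$ is Lipschitz and satisfies $m(t,x+1)=m(t,x)+1$. Since $\rho>0$ almost everywhere, preimages of null sets under $(t,x)\mapsto(t,m)$ are null. So if $\phi(t,m)$ is Lipschitz and $\varphi=\phi(t,m(t,x))$, the chain rule gives
\begin{equation}\label{eq:chain}
\dot\varphi=\phi_t,\qquad\partial_x\varphi=\rho\phi_m .
\end{equation}
From now on, functions of $(t,m)$ are always evaluated at $m=m(t,x)$, and $\mathrm dm$ stands for $\rho\dd x$.

\section{Technical estimates on the collision operator}\label{s:coll}

In this section $f$ depends on $v$ only. If $f$ is replaced by $Af(Bv+c)$ with $A,B>0$, then $N$, $D$ and $\Psi$ are multiplied by $A^2B^{-7}$, and $\cR$ is unchanged. To prove Theorem~\ref{t:flux} we may therefore assume that $f$ is \emph{normalised}:
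\[
\rho=1,\qquad u=0,\qquad N=1 .
\]
Jensen's inequality then gives $\nu_f(v)\ge|v|$, and so $\int|v|f\le1$. The triangle inequality gives $1=N\le2\nu_f(v)$. In summary,
\begin{equation}\label{eq:norm}
\int|v|f\dd v\le1,\qquad\tfrac13\jv\le\nu_f(v)\le2\jv .
\end{equation}
No bound on the energy is available or used. The barrier is
\[
g(v)=\jv^{-6}.
\]

\subsection{Estimate at a contact point}

\begin{prop}[Balanced collisions at a contact point]\label{p:contact}
Let $f$ be normalised, and let $v$ be such that $f(v)=\Lambda g(v)$ with $\Lambda\ge1$. Put $\bar f=f\one_{\{f\le\Lambda g\}}$. Then
\[
\cI(v):=\iint\min(ff_*,\bar f'\bar f'_*)\,|v-v_*|\dd\sigma\dd v_*\lesssim\Lambda^{-1/60}\jv f(v).
\]
\end{prop}

\begin{proof}
Since $\bar f\le\Lambda$, Lemma~\ref{l:gain} gives a first bound,
\begin{equation}\label{eq:I1}
\cI(v)\le Q^+(\bar f,\bar f)(v)\lesssim\Lambda^{5/6}\jv^{1/2}=\Lambda^{-1/6}\jv^{11/2}\cdot\jv f(v).
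\end{equation}
We claim a second bound,
\begin{equation}\label{eq:I2}
\cI(v)\lesssim\jv^{-2/3}\cdot\jv f(v).
\end{equation}
The proposition follows by using \eqref{eq:I1} if $\jv\le\Lambda^{1/40}$, and \eqref{eq:I2} otherwise.

For $|v|\le2$ the claim follows from $\cI\le\nu_ff$. Let $|v|\ge2$. Split $\bar f=\bar f_1+\bar f_2$, where the bulk $\bar f_1$ is the restriction of $\bar f$ to $\{|z|<|v|/2\}$. On the rest, the barrier gives
\[
\bar f_2\le2^6f(v).
\]
Since $|v'|^2+|v'_*|^2\ge|v|^2$, the velocities $v'$ and $v'_*$ cannot both lie in the bulk. Hence, for any $R>0$, we have $\cI\le2\mathcal G+\mathcal B_1+\mathcal B_2$ with
\begin{gather*}
\mathcal G=\iint_{|v_*|\le R}\bar f_2(v')\bar f_1(v'_*)\,|v-v_*|\dd\sigma\dd v_*,\\
\mathcal B_1=f(v)\int_{|v_*|>R}f_*|v-v_*|\dd v_*,\qquad\mathcal B_2=Q^+(\bar f_2,\bar f_2)(v).
\end{gather*}

We write the good term $\mathcal G$ in the variables \eqref{eq:carl}. For fixed $z$, the condition $|w+z-v|\le R$ confines $w$ to a planar set of area at most $\pi R^2$. Moreover $|z-v|\ge|v|/2$ in the bulk. Therefore
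\[
\mathcal G\le2^6f(v)R^2\int\frac{\bar f_1(z)}{|z-v|}\dd z\le2^7R^2|v|^{-1}f(v).
\]
The two other terms involve a pair of fast particles. By \eqref{eq:norm}, $\mathcal B_1\le(|v|/R+1)f(v)$. Also $\|\bar f_2\|_{L^1}\le2/|v|$ and $\nu_{\bar f_2}(v)\le3$, so Lemma~\ref{l:gain} gives
\[
\mathcal B_2\lesssim f(v)^{5/6}\jv^{-2/3}=\Lambda^{-1/6}\jv^{1/3}f(v).
\]
The choice $R=|v|^{2/3}$ proves \eqref{eq:I2}.
\end{proof}

\subsection{The part of the density above the barrier}

\begin{prop}[Control of large values and large velocities]\label{p:above}
Let $f$ be normalised, let $S\subset\R^3$ be measurable, and put $W=\int_S\jv f$. Then
\[
\int_S\jv f\,\big(|\log f|+\log\jv\big)\dd v\lesssim D+\sqrt W .
\]
\end{prop}

\begin{proof}
Put $\kappa=1/60$, $\Lambda=f/g$, $a=ff_*$ and $b=f'f'_*$. In each collision, the largest of the four values of $\Lambda$ is attained at one of the four velocities. By the symmetries of $\mu$ and of $\min(a,b)$, we may assume that it is attained at $v$, at the cost of a factor $4$. In that case $\Lambda(v)g$ lies above $f$ at $v'$ and $v'_*$. So Proposition~\ref{p:contact} gives
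\begin{equation}\label{eq:minab}
\int_{\{\Lambda(v)\ge1\}}\min(a,b)\,\Lambda(v)^\kappa\dd\mu\le4\int_{\{\Lambda\ge1\}}\Lambda^\kappa\,\cI\dd v\lesssim\int\jv f\dd v\le2 .
\end{equation}
For $y>0$ we have
\[
a\log y\le a\log_+(a/b)+y\min(a,b)\le a+(a-b)\log(a/b)+y\min(a,b).
\]
The first inequality is $\log t\le t$, used with $t=y$ if $a\le b$ and with $t=yb/a$ otherwise. The second follows from $b\log_+(a/b)\le a$. We may assume $W>0$. Take $y=W\Lambda(v)^\kappa/2$ and integrate over $v\in S\cap\{\Lambda\ge1\}$. Using \eqref{eq:norm}, \eqref{eq:minab} and $W\le2$, we obtain
\[
\int_S\jv f\log_+\Lambda\dd v\lesssim W\log\frac2W+W+D\lesssim\sqrt W+D .
\]

Where $f\ge\jv^{-5}$ we have $\Lambda\ge\jv$, and so $|\log f|+\log\jv\le6\log\Lambda$. Where $f<\jv^{-5}$ we have $|\log f|+\log\jv\le2|\log f|$ and $f\log^2f\lesssim f^{9/10}\le\jv^{-9/2}$. By the Cauchy--Schwarz inequality, this second region contributes at most $C\sqrt W$.
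\end{proof}

\subsection{The case of small entropy production}

\begin{prop}[Distance to a Maxwellian]\label{p:small}
There are $\delta_0>0$ and a compact set of Maxwellians with the following property. If $f$ is normalised and $D\le\delta_0$, then for some $M$ in this set
\[
\|\sqrt f-\sqrt M\|_*+\int\jv\big(|f-M|+|f\log f-M\log M|\big)\dd v\lesssim\sqrt D .
\]
\end{prop}

\begin{proof}
\emph{Step 1: compactness.} Let $M^\circ$ be the only normalised Maxwellian. We show that if $f_n$ are normalised and $D(f_n)\to0$, then $f_n\to M^\circ$ in $L^1$.

By Proposition~\ref{p:above} with $S=\R^3$, the sequence $\jv f_n$ is uniformly integrable and tight. Along a subsequence it converges weakly in $L^1$ to some $\jv f$. Then $\nu_{f_n}\to\nu_f$ pointwise, $f$ is normalised, and $f_n\otimes f_n\to f\otimes f$ weakly in $L^1(\mu)$. By \eqref{eq:hell}, $ff_*=f'f'_*$ almost everywhere. This implies that $f$ is a Maxwellian \cite{Vi}: the identity is preserved by convolution with a Gaussian, which reduces the claim to the classical case of smooth positive functions. So $f=M^\circ$.

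The truncations $\min(f_n,K)\one_{\{|v|\le K\}}$ approximate $f_n$ in $L^1(\jv\dd v)$, uniformly in $n$, as $K\to\infty$. By Lemma~\ref{l:gain}(2), the sequence $Q^+(f_n,f_n)$ is therefore relatively compact in $L^1$. By \eqref{eq:hell}, so is $\nu_{f_n}f_n$. Since $\nu_{f_n}\ge\frac13$ converges pointwise, the convergence of $f_n$ is strong.

\emph{Step 2: a linear rate.} Let $M$ minimise $\|\sqrt f-\sqrt M\|$ over a fixed compact neighbourhood of $M^\circ$ in the five-parameter family of Maxwellians. Put $\xi=\sqrt f-\sqrt M$. If $\delta_0$ is small, Step~1 shows that $\|\xi\|$ is small and that the minimiser is interior. Hence $\xi=\xi^\perp$, and Lemma~\ref{l:coer} gives $\|\xi\|_*\lesssim\sqrt D$. The bound on $\int\jv|f-M|$ follows by the Cauchy--Schwarz inequality.

Let $S=\{f>4M\}$. Outside $S$, the inequality $z|\log z|\lesssim|z-1|$ on $[0,4]$ gives
\[
|f\log f-M\log M|\lesssim\jv^2|f-M|\lesssim\jv^2\sqrt M\,|\xi| .
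\]
On $S$ we have $\sqrt M\le\xi$, so $M|\log M|$ obeys the same bound. These terms contribute $O(\sqrt D)$. Finally $f\le4\xi^2$ on $S$, so $\int_S\jv f\lesssim D$. Proposition~\ref{p:above} then gives $\int_S\jv f|\log f|\lesssim\sqrt D$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:flux}}

Let $f$ be normalised, so that $\Psi=\int v_1f\log f$ and $\cR=s-\frac32\log(2\pi e\theta_1)$.

Suppose first that $D\ge\delta_0$. Proposition~\ref{p:above} gives $|\Psi|+|s|\lesssim1+D\lesssim D$. Gibbs' inequality with $F$ proportional to $\exp(-v_1^2/(2\theta_1)-|v_2|-|v_3|)$ gives $s\le\frac12\log\theta_1+C$. Hence $\cR\le C-2s\lesssim D$.

Suppose now that $D\le\delta_0$. Let $M$ be given by Proposition~\ref{p:small}, with parameters $\rho_M,u_M,\theta_M$, and let $\xi=\sqrt f-\sqrt M$. Then $|\rho_M-1|+|u_M|\lesssim\sqrt D$. Since $\int v_1M\log M=(u_M)_1\int M\log M$, we get $|\Psi|\lesssim\sqrt D$. We also have
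\[
s=\tfrac32\log(2\pi e\theta_M)+O(\sqrt D),\qquad\theta_1\ge\int v_1^2\big(M+2\sqrt M\xi\big)\dd v\ge\theta_M-C\sqrt D .
\]
After decreasing $\delta_0$ if necessary, this gives $\cR\le C\sqrt D$. \qed

\subsection{Estimate of the stress}

The last estimate of this section is only needed close to a given Maxwellian.

\begin{lemma}[Anisotropy of the temperature]\label{l:stress}
Let $\bar M$ lie in a compact set and let $f$ have finite energy. If $h=h(f|\bar M)$ is small enough, then $|\theta_1-\theta|\lesssim\sqrt D+h$.
\end{lemma}

\begin{proof}
Let $\xi=\sqrt f-\sqrt{\bar M}$. Then $\|\xi\|^2\le h$, so $\|\xi^\perp\|\lesssim\sqrt D+h$ by Lemma~\ref{l:coer}.

Fix $K$ so large that $f>K\sqrt{\bar M}$ implies $\log(f/\bar M)-1\ge c\jv^2$. On that set $\xi^2\le f$, and the integral of $\jv^2f$ is $O(h)$. On its complement $|\xi|\lesssim\bar M^{1/4}$, so $\xi^2\lesssim|\xi|\,|\xi-\xi^\perp|+\bar M^{1/4}|\xi^\perp|$. Hence
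\[
\int\jv^2\xi^2\dd v\lesssim h+\|\xi\|^2+\|\xi^\perp\|\lesssim\sqrt D+h .
\]
Let $\bar u$ be the velocity of $\bar M$, and put $A(v)=(v_1-\bar u_1)^2-\frac13|v-\bar u|^2$. The function $A\sqrt{\bar M}$ is orthogonal to $\sqrt{\bar M}\operatorname{span}\{1,v,|v|^2\}$. Therefore
\[
\rho(\theta_1-\theta)+\rho A(u)=\int Af\dd v=2\int A\sqrt{\bar M}\,\xi^\perp\dd v+\int A\xi^2\dd v=O(\sqrt D+h).
\]
Since $h$ is small, $\rho$ is bounded below and $\rho|A(u)|\lesssim h$.
\end{proof}

\section{Relative energy and proof of the limit}\label{s:proof}

In this section $f$ is a solution of \eqref{eq:B} with $H(f(0)|M_0)\le H_0$, and constants may depend on $H_0$ and $T$. Put
\[
\cD(t)=\frac1\eps\int_0^t\!\!\int_\T D\dd x\dd t' .
\]
By \eqref{eq:ent} and the conservation laws, $H(f(t)|M_0)+\cD(t)\le H_0$. In view of \eqref{eq:e}, the total energy and $\int\rho\log_+\rho\dd x$ are bounded.

\subsection{The entropy flux vanishes in the limit}

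\begin{prop}[Space-time bound on the entropy flux]\label{p:Psi}
For $\ell\in(0,\frac14]$ and $t\le T$,
\[
\int_0^t\!\!\int_\T|\Psi|\dd x\dd t'\lesssim\sqrt{\frac{\eps\cD(t)}\ell}+\Big(\eps+\frac1{|\log\ell|}\Big)\cD(t).
\]
In particular the left-hand side is $O(1/|\log\eps|)$.
\end{prop}

\begin{proof}
We adapt the interaction estimate of \cite[Section~3]{Zhu}. Let $\mathbf N$ and $\mathbf D=\eps\cD(t)$ be the integrals of $N$ and $D$ over $[0,t]\times\T$. Both are finite. Let $\beta_\ell$ be the supremum over all times of the mass contained in an interval $J$ of length $2\ell$. Splitting $J$ according to whether $\rho\le|J|^{-1/2}$ gives $\beta_\ell\lesssim1/|\log\ell|$.

Let $\chi$ be the periodic function equal to $\frac12\operatorname{sgn}(z)(1-|z|/\ell)_+$ for $|z|\le\frac12$. Then $\chi'=\delta_0-\frac1{2\ell}\one_{\{|z|<\ell\}}$. The functional
\[
I=\int\chi(x-y)\operatorname{sgn}(v_1-w_1)f(x,v)f(y,w)\dd x\dd y\dd v\dd w
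\]
satisfies $|I|\le\frac12$. With $N_1=\iint|v_1-w_1|f(x,v)f(x,w)\dd v\dd w$, the equation gives
\begin{align*}
\frac{\mathrm dI}{\mathrm dt}=\int N_1\dd x&-\frac1{2\ell}\int_{|x-y|<\ell}|v_1-w_1|f(x,v)f(y,w)\\
&+\frac2\eps\int\chi(x-y)\operatorname{sgn}(v_1-w_1)Q(f,f)(x,v)f(y,w).
\end{align*}
This identity is justified by mollifying $\chi$, since $f$ is bounded with integrable decay. Using the energy bound and \eqref{eq:hell}, we find
\[
\int_0^t\!\!\int N_1\dd x\dd t'\le\frac C\ell+\frac{2\beta_\ell}\eps\sqrt{\mathbf N\mathbf D}.
\]
Next, $\int|\sigma_1|ff_*\dd\mu=N/2$, while $\int|\sigma_1|f'f'_*\dd\mu=N_1$ by the symmetry of $\mu$. So \eqref{eq:hell} gives $N\le2N_1+4\sqrt{ND}$. Combining the two bounds,
\[
\sqrt{\mathbf N}\lesssim\ell^{-1/2}+\Big(1+\frac{\beta_\ell}\eps\Big)\sqrt{\mathbf D}.
\]
By Theorem~\ref{t:flux} the integral of $|\Psi|$ is at most $C(\sqrt{\mathbf N\mathbf D}+\mathbf D)$, which is the claim. For the last assertion, take $\ell=\sqrt\eps/4$.
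\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:second}]
Apply \eqref{eq:ent} to $\varphi=\phi(m)$. By \eqref{eq:chain}, $\dot\varphi=0$ and $\tau\Psi\partial_x\varphi=\Psi\phi'(m)$. Then use Proposition~\ref{p:Psi}.
\end{proof}

\subsection{The reference flow in the mass coordinate}

Call a shock-free flow \emph{regular} if $\tilde u$ and $\tilde p$ are Lipschitz up to $t=0$. Fix such a flow, and assume that $H(f(0)|\tilde M(0))\le1$. By \eqref{eq:tri} this bounds $H_0$.

From now on, $C$ and the constants in $\lesssim$ may depend on $T$, on the pointwise and $BV$ bounds of the flow, and on the lower bound for $\partial_x\tilde u$. They do \emph{not} depend on the Lipschitz norms of $\tilde u$ and $\tilde p$. Constants which may depend on these norms are written $C_L$.

Let $\tilde m(t,x)$ be the mass coordinate of the flow, with $\tilde m(0,0)=0$, and let $\tilde X(t,\cdot)$ be the inverse of $\tilde m(t,\cdot)$. This change of variables is bi-Lipschitz. Denote by $\tilde\tau$, $U$, $p$ and $\omega$ the functions $1/\tilde\rho$, $\tilde u$, $\tilde p$ and $\partial_x\tilde u$ in the variables $(t,m)$. The Lagrangian form of \eqref{eq:E} (see \cite{Wa}) is
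\begin{equation}\label{eq:lag}
\tilde X_t=U,\qquad\tilde X_m=\tilde\tau,\qquad\tilde\tau_t=U_m=\omega\tilde\tau,\qquad U_t+p_m=0,
\end{equation}
together with $(3p\tilde\tau+U^2)_t+2(pU)_m=0$. Since $U$ and $p$ are Lipschitz, the last equation reduces to $3\tilde\tau p_t+5p\tilde\tau_t=0$. Thus
\[
\tilde\tau=a(m)\,p^{-3/5},\qquad p_t=-\tfrac53\omega p,\qquad-C\le\omega\le C_L,
\]
where $a$ is a periodic $BV$ function, bounded away from zero.

The function $a$ may jump, so we approximate it \emph{from below}. Let $\bar a$ be any periodic Lipschitz function with $\inf a\le\bar a\le a$. Put
\[
\bar\tau=\bar a\,p^{-3/5}\le\tilde\tau,\qquad\bar\theta=p\bar\tau,\qquad\bar s=\log\bar\tau+\tfrac32\log(2\pi e\bar\theta).
\]
Then $\bar\theta_t=-\frac23\omega\bar\theta$ and $\bar s_t=0$. Let $\bar M$ be the Maxwellian with parameters $(1/\bar\tau,Ue_1,\bar\theta)$. We recall that all these functions are evaluated at the mass coordinate $m(t,x)$ of the \emph{kinetic} solution. Define
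\[
\ee=\frac{h(f|\bar M)}\rho,\qquad\cE(t)=\int\bar\theta\,\ee\dd m,\qquad Y(t,x)=x-\tilde X(t,m(t,x)),\qquad\mathcal Y(t)=\int Y^2\dd m .
\]
The function $Y$ is the displacement between the two flows. It is periodic and Lipschitz, and by \eqref{eq:chain} and \eqref{eq:lag},
\begin{equation}\label{eq:Y}
\dot Y=u_1-U,\qquad\partial_xY=\rho(\tau-\tilde\tau).
\end{equation}

\subsection{Estimates of the relative pressure}

The time derivative of $\cE$ will involve the quantities
\[
\cP=P-p+\frac53p\Big(\frac\tau{\bar\tau}-1\Big)-\frac23p\,(s-\bar s),\qquad P^\sharp=P\,\one_{\{\tau\le\bar\tau/2\}} .
\]

\begin{lemma}[Pointwise bounds]\label{l:press}
There is $c>0$ such that
\begin{align}
|P-p|&\lesssim\sqrt\ee+\ee+P^\sharp,\label{eq:p1}\\
(P-p)(\tau-\bar\tau)&\le C\ee-cP^\sharp,\label{eq:p2}\\
\cP&\le C\big(\ee+P^\sharp+\tau\sqrt D\big),\label{eq:p3}\\
\cP&\ge-C\tau\big(\sqrt D+D\big).\label{eq:p4}
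\end{align}
\end{lemma}

\begin{proof}
Put $\alpha=\tau/\bar\tau$, $\beta=\theta/\bar\theta$ and $\beta_1=\theta_1/\bar\theta$, so that $P/p=\beta_1/\alpha$. By \eqref{eq:e}, $\Phi(\alpha)+\Phi(\beta)+k\le\ee$. Gibbs' inequality, with the Gaussian that has the same mean and the same three coordinate variances as $f$, gives $\frac12\Phi(\beta_1)\le\frac32\Phi(\beta)+k\le\ee$. We also use $|z-1|\lesssim\sqrt{\Phi(z)}+\Phi(z)$.

\emph{Proof of \eqref{eq:p1} and \eqref{eq:p2}.} If $\alpha\le\frac12$, then $\ee\gtrsim1$ and $(P-p)(\tau-\bar\tau)\le p\bar\tau-\frac12\bar\tau P$, and both bounds follow. If $\alpha>\frac12$, then $|\alpha-1|/\alpha\lesssim\min(1,\sqrt\ee)$. This gives \eqref{eq:p1}, and also
\[
(P-p)(\tau-\bar\tau)=\bar\theta\,\frac{(\beta_1-1)(\alpha-1)-(\alpha-1)^2}\alpha\le C\ee .
\]

\emph{Proof of \eqref{eq:p3}.} We have $s-\bar s=\log\alpha+\frac32\log\beta-k$ and $\cR=\frac32\log(\beta/\beta_1)-k$. Hence
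\begin{equation}\label{eq:Pid}
\frac\cP p=\Phi\Big(\frac{\beta_1}\alpha\Big)+\frac53\Phi(\alpha)-\frac23\cR .
\end{equation}
If $\ee\le c_0$ with $c_0$ small, then $\alpha,\beta,\beta_1\in[\frac12,2]$. In this case \eqref{eq:Pid} and Lemma~\ref{l:stress} give $\cP\lesssim\ee+|\theta_1-\theta|\lesssim\ee+\tau\sqrt D$. If $\ee>c_0$, the definition of $\cP$ and \eqref{eq:p1} give $\cP\lesssim1+\ee+P^\sharp\lesssim\ee+P^\sharp$.

\emph{Proof of \eqref{eq:p4}.} We may assume that $\cP<0$. Let $r=N/\rho^2$ be the mean relative speed, so that $\int|v-u|f\le\rho r$. Gibbs' inequality with $F$ proportional to $e^{-|v-u|/r}$ gives $s\le\log\tau+3\log r+C$. By the definition of $\cP$,
\[
0>\frac\cP p\ge\frac53\alpha-\frac23\log\alpha-2\log r-C\ge\alpha-2\log r-C .
\]
So $r\gtrsim e^{\alpha/2}$, which implies $r\gtrsim1$ and $\rho r\gtrsim1$. Now \eqref{eq:Pid} and Theorem~\ref{t:flux} give
\[
-\rho\cP\le\frac23p\,\rho\cR\lesssim\sqrt{\frac Dr}+\frac D{\rho r}\lesssim\sqrt D+D .\qedhere
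\]
\end{proof}

\subsection{The relative energy inequality}

\begin{prop}[Relative energy inequality]\label{p:energy}
For $t\le T$,
\[
\cE(t)+\mathcal Y(t)+\cD(t)\le C\Big(\cE(0)+\mathcal Y(0)+\int_0^t(\cE+\mathcal Y)\dd t'\Big)+C_L\,\mathrm{Err}(t),
\]
where
\[
\mathrm{Err}(t)=\|a-\bar a\|_{L^1}+\int_0^t\!\!\int_\T\Big(\sqrt D+D+(1+\|\bar a'\|_\infty)|\Psi|\Big)\dd x\dd t' .
\]
\end{prop}

\begin{proof}
\emph{Step 1: evolution of $\cE$.} Expanding the definition,
\[
\cE=\frac12\iint|v|^2f\dd v\dd x+\int\Big[-Uu_1+\frac12U^2-\bar\theta s+\bar\theta\Big(\bar s-\frac52\Big)\Big]\dd m+\int p\dd x .
\]
The first term is constant. The last has derivative $\int(p_t\tau-u_1p_m)\dd m$. For the others we use \eqref{eq:bal}--\eqref{eq:chain}, together with the identities
\[
U_t=-p_m,\qquad\tfrac52\bar\theta_t=\bar\tau p_t,\qquad\bar s_t=0,\qquad\int Up_m\dd m=-\int pU_m\dd m .
\]
The result is
\[
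\ddt\cE+\frac1\eps\int\bar\theta D\dd x\le\int\bar\theta_m\Psi\dd x+\int\mathcal S\dd m,
\]
with
\[
\mathcal S=-U_m(P-p)-\bar\theta_t(s-\bar s)+p_t(\tau-\bar\tau)=-\omega\big[\bar\tau\cP+(\tilde\tau-\bar\tau)(P-p)\big].
\]
Where $\omega>0$, we use \eqref{eq:p4}, $P\ge0$ and $0\le\tilde\tau-\bar\tau\lesssim a-\bar a$. Where $\omega\le0$, we use $|\omega|\le C$, \eqref{eq:p1} and \eqref{eq:p3}. In both cases
\[
\mathcal S\le C(\ee+P^\sharp)+C_L\big[a-\bar a+\tau(\sqrt D+D)\big].
\]
Since $|\bar\theta_m|\le C_L(1+\|\bar a'\|_\infty)$, we obtain
\begin{equation}\label{eq:step1}
\cE(t)+c\,\cD(t)\le\cE(0)+C\int_0^t\cE\dd t'+C\int_0^t\!\!\int P^\sharp\dd m\dd t'+C_L\,\mathrm{Err}(t).
\end{equation}

\emph{Step 2: a virial identity.} Apply \eqref{eq:bal} to the test functions $Y$ and $UY$. By \eqref{eq:lag}, \eqref{eq:Y} and one integration by parts in $x$,
\[
\ddt\int(u_1-U)Y\dd m=\int\Big[(u_1-U)^2+(P-p)(\tau-\tilde\tau)\Big]\dd m .
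\]
Since $\tilde\tau\ge\bar\tau$ and $P\ge0$, the bound \eqref{eq:p2} gives $(P-p)(\tau-\tilde\tau)\le C\ee-cP^\sharp+C(a-\bar a)$. Therefore
\begin{equation}\label{eq:step2}
\int_0^t\!\!\int P^\sharp\dd m\dd t'\lesssim\sqrt{\cE(t)\mathcal Y(t)}+\cE(0)+\mathcal Y(0)+\int_0^t\cE\dd t'+\|a-\bar a\|_{L^1}.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eq:Y},
\[
\mathcal Y(t)\le\mathcal Y(0)+C\int_0^t(\cE+\mathcal Y)\dd t' .
\]
Insert \eqref{eq:step2} into \eqref{eq:step1}, use $C\sqrt{\cE\mathcal Y}\le\frac12\cE+C'\mathcal Y$, and add a large multiple of the last inequality.
\end{proof}

\subsection{Return to Eulerian variables}

Write $H(t)=H(f(t)|\tilde M(t))$ and $y(t)=\|Y(t)\|_{L^\infty}$. When $\bar a=a$, the Maxwellian $\bar M$ at $(t,x)$ is $\tilde M(t,x-Y)$. For a $BV$ function $\Theta$ on $\T$ we have
\[
\int|\Theta(x-Y(x))-\Theta(x)|\dd x\le2y\,\mathrm{TV}(\Theta).
\]
Two applications of \eqref{eq:tri}, one to replace $\bar a$ by $a$ and one to remove the shift, give
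\begin{equation}\label{eq:conv}
H\lesssim\cE+y+\|a-\bar a\|_{L^1},\qquad\cE\lesssim H+y+\|a-\bar a\|_{L^1}.
\end{equation}
If the flow is Lipschitz and $\bar a=a$, the same argument gives \eqref{eq:conv} with $y^2$ in place of $y$, and with constants depending on its Lipschitz norm.

It remains to estimate $y$. At time zero, $|m-\tilde m|\le\|\rho-\tilde\rho\|_{L^1}$, so Pinsker's inequality applies. At later times, \eqref{eq:Y} gives $y\le\sqrt{\mathcal Y}+\int|\tau-\tilde\tau|\dd m$. The last integral is at most $2$, and at most $C(\sqrt\cE+\cE+\|a-\bar a\|_{L^1})$. Hence
\begin{equation}\label{eq:y}
\mathcal Y(0)\le y(0)^2\lesssim H(0),\qquad y(t)^2\lesssim\mathcal Y(t)+\cE(t)+\|a-\bar a\|_{L^1}.
\end{equation}

\subsection{Proof of Theorem~\ref{t:main}, part~\eqref{i:1}}

Here $a$ is Lipschitz, we take $\bar a=a$, and all constants may depend on the flow. We have $\int_0^t\!\int\sqrt D\le\sqrt{T\eps\cD(t)}$ and $\int_0^t\!\int D=\eps\cD(t)$. So Proposition~\ref{p:Psi} gives
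\[
C_L\,\mathrm{Err}(t)\le C\sqrt{\frac{\eps\cD(t)}\ell}+C\Big(\eps+\frac1{|\log\ell|}\Big)\cD(t).
\]
Fix $\ell$ small, and then $\eps_0$ small, so that the right-hand side is at most $\cD(t)+C\eps$ for all $\eps\le\eps_0$. Proposition~\ref{p:energy} and Gronwall's lemma then give
\[
\cE(t)+\mathcal Y(t)\lesssim\cE(0)+\mathcal Y(0)+\eps .
\]
The Lipschitz version of \eqref{eq:conv}, with \eqref{eq:y}, turns this into $H(t)\lesssim H(0)+\eps$. For $\eps>\eps_0$ it is enough to note that $H(t)\lesssim H(f(t)|M_0)+1\lesssim1$. \qed

\subsection{Proof of Theorem~\ref{t:main}, part~\eqref{i:2}}

Consider first a regular flow, and assume that $H_*:=\limsup_{\eps\to0}H(f_\eps(0)|\tilde M(0))<1$. Take
\[
\bar a(m)=\inf_{m'}\big\{a(m')+|m-m'|/\delta\big\}.
\]
This function is Lipschitz, satisfies $\inf a\le\bar a\le a$, and converges to $a$ at every point of continuity as $\delta\to0$. For fixed $\delta$, Proposition~\ref{p:Psi} shows that $\mathrm{Err}(T)\to\|a-\bar a\|_{L^1}$ as $\eps\to0$. Proposition~\ref{p:energy}, Gronwall's lemma, \eqref{eq:conv} and \eqref{eq:y} give
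\[
\limsup_{\eps\to0}\sup_{t\le T}\,(\cE+y^2)\le C\sqrt{H_*}+C_L\|a-\bar a\|_{L^1}.
\]
Use \eqref{eq:conv} once more and let $\delta\to0$. We obtain
\begin{equation}\label{eq:holder}
\limsup_{\eps\to0}\sup_{t\le T}H(f_\eps(t)|\tilde M(t))\le CH_*^{1/4},
\end{equation}
where $C$ does not depend on the Lipschitz norms of $\tilde u$ and $\tilde p$.

Now take any shock-free flow, and let $H(f_\eps(0)|\tilde M(0))\to0$. For $t_0>0$, the shifted flow $\tilde M(t_0+\cdot)$ is regular on $[0,T-t_0]$, and \eqref{eq:holder} holds for it with a constant independent of $t_0$. By continuity in time,
\[
\eta(t_0):=\sup_{t\le T-t_0}\int d\big(\tilde M(t+t_0),\tilde M(t)\big)^2\dd x\longrightarrow0\qquad\text{as }t_0\to0 .
\]
We apply \eqref{eq:tri} at time zero, then \eqref{eq:holder}, then \eqref{eq:tri} at time $t$. For small $t_0$ this gives
\[
\limsup_{\eps\to0}\sup_{t\le T-t_0}H(f_\eps(t)|\tilde M(t))\lesssim\eta(t_0)^{1/4}.
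\]
Letting $t_0\to0$ concludes the proof. \qed

\section{Relaxing the preparation of the initial data}\label{s:layer}

We now prove part~\eqref{i:3} of Theorem~\ref{t:main}. It is enough to find times $t_\eps\to0$ such that
\begin{equation}\label{eq:goal}
H(f_\eps(t_\eps)|\tilde M(0))\to0 .
\end{equation}
Indeed, part~\eqref{i:2} then applies to $f_\eps(t_\eps+\cdot)$, and the shift in time is removed by \eqref{eq:tri}.

\subsection{The homogeneous relaxation}

For each $x$, let $F(t,x,\cdot)$ solve $\partial_tF=Q(F,F)$ with initial datum $f_0(x,\cdot)$. By the result quoted after Definition~\ref{d:sol}, $F\le C_K\jv^{-q}$ for $t\le K$, uniformly in $x$. We use two classical facts about the homogeneous hard-sphere equation. The third moment of $F$ is bounded for all times \cite{El}. The entropy identity holds \cite{Lu}:
\begin{equation}\label{eq:Hid}
\int F\log F\dd v\,\Big|_{t=K}=\int f_0\log f_0\dd v-\int_0^KD(F)\dd t .
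\end{equation}

These facts imply the well-known relaxation
\begin{equation}\label{eq:relax}
H(F(K)|\tilde M(0))\to0\qquad\text{as }K\to\infty .
\end{equation}
Indeed, fix $x$. The function $h(F(t)|\tilde M(0))$ is nonincreasing, and $D(F(t_n))\to0$ along some sequence of times. Since the temperature is constant and the third moment is bounded, $N(F)$ stays in a compact subset of $(0,\infty)$. By Proposition~\ref{p:small} and scaling, $F(t_n)$ converges in $L^1$ and in entropy to a Maxwellian. The bound on the third moment identifies it as $\tilde M(0,x)$. Dominated convergence in $x$ gives \eqref{eq:relax}.

\subsection{Comparison in the initial layer}

Put $\hat f_\eps(t)=f_\eps(\eps t)$, so that $\partial_t\hat f_\eps+\eps v_1\partial_x\hat f_\eps=Q(\hat f_\eps,\hat f_\eps)$. The next proof is a weak-strong argument in the manner of \cite{Li}. It needs pointwise bounds only on $F$.

\begin{lemma}[Initial layer]\label{l:layer}
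For every $t\ge0$, $\jv^2(\hat f_\eps(t)-F(t))\to0$ in $L^1(\T\times\R^3)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Write $f=\hat f_\eps$ and $G(t,x,v)=F(t,x-\eps tv_1,v)$, and let $t\le K$. Then
\[
\partial_tG+\eps v_1\partial_xG=Q(G,G)+r_\eps,\qquad G(0)=f_0 .
\]
Translations are continuous in $L^1$, and $F,G\le C_K\jv^{-q}$ with $q>6$. So for each $t$, both $\jv^3(G-F)$ and $\jv^2r_\eps$ tend to zero in $L^1$, and they are bounded there uniformly in $t$.

Let $\zeta=(G-f)_+$. The functions $f$ and $G$ have the same total mass and energy, so
\[
\iint\jv^2|G-f|=2\iint\jv^2\zeta .
\]
On the set $\{G>f\}$, using $f\ge G-\zeta\ge0$ in the gain term,
\[
Q(G,G)-Q(f,f)\le2Q^+(G,\zeta)-\nu_G\,\zeta+G\,\nu_{(f-G)_+}.
\]
The conservation of energy in collisions gives
\[
\int\jv^2\big(2Q^+(G,\zeta)-\nu_G\,\zeta\big)\dd v=\iint|v-v_*|\,\langle v_*\rangle^2G_*\,\zeta\dd v_*\dd v .
\]
Since $|v-v_*|\le\jv\langle v_*\rangle$ and $\int\jv^3G\dd v\le C_K$, we conclude that
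\[
\ddt\iint\jv^2\zeta\le C_K\iint\jv|G-f|+\iint\jv^2|r_\eps|\le2C_K\iint\jv^2\zeta+\iint\jv^2|r_\eps| .
\]
Gronwall's lemma ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}, part~\eqref{i:3}}

Fix $K>0$. By Lemma~\ref{l:layer} and Fatou's lemma,
\[
\liminf_{\eps\to0}\int_0^K\!\!\int D(\hat f_\eps)\dd x\dd t\ge\int_0^K\!\!\int D(F)\dd x\dd t .
\]
The entropy inequality for $\hat f_\eps$ and the identity \eqref{eq:Hid} then give
\[
\limsup_{\eps\to0}\iint\hat f_\eps(K)\log\hat f_\eps(K)\le\iint F(K)\log F(K).
\]
Since $|\log\tilde M(0)|\lesssim\jv^2$, the other terms in the relative entropy converge by Lemma~\ref{l:layer}. Hence
\[
\limsup_{\eps\to0}H(f_\eps(\eps K)|\tilde M(0))\le H(F(K)|\tilde M(0)).
\]
By \eqref{eq:relax}, we obtain \eqref{eq:goal} with $t_\eps=\eps K_\eps$, provided that $K_\eps\to\infty$ slowly enough. \qed

\end{document}
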